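\documentclass[10pt]{article}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\newtheorem{corollaryA}[theoremA]{Corollary}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dep}{dep}

\title{Does a random substrate pin the discrete Gaussian surface?}
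\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional discrete Gaussian surface on a uniformly random substrate is thermally rough at every positive temperature. On a typical substrate, its covariance agrees to leading order with that of the Gaussian free field at the same temperature, and its heights satisfy a quenched central limit theorem.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A standard model for the surface of a crystal grown on an uneven substrate is the random height function with law
\begin{equation}\label{e:model}
\mu_a(\phi)\propto\exp\Bigl(-\frac\beta2\sum_{x\sim y}\bigl(\phi(x)-\phi(y)\bigr)^2\Bigr)\;,\qquad \phi(x)\in a(x)+\Z\;.
\end{equation}
Here $\beta>0$ is the inverse temperature, $a(x)\in\R/\Z$ is the height of the \emph{substrate}, and $x$ ranges over the box $D_N=\{-N,\dots,N\}^2$, outside of which $\phi$ vanishes. Without the constraint on $\phi(x)$ one obtains the Gaussian free field (GFF), for which $\phi(0)$ has variance $(2\pi\beta)^{-1}\log N+O(1)$.

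The flat substrate $a=0$ gives the discrete Gaussian model, which has a \emph{roughening transition}. The variance of $\phi(0)$ is of order $\log N$ for small $\beta$ \cite{FS}, while for large $\beta$ the integer constraint pins the surface and the variance stays bounded \cite{BW}. This article concerns the case where the $a(x)$ are independent and uniform. This is the disordered substrate model of Toner and DiVincenzo \cite{TD}, and also the infinite activity case of the random-phase sine-Gordon model of Cardy and Ostlund \cite{CO}. We determine whether a typical such substrate pins the surface at low temperature.

\paragraph{The model.}
Some of our results hold on any graph, so we give the definition in that generality.

\begin{definition}\label{d:model}
A \emph{network} is a finite connected multigraph with vertex set $V\cup\{\partial\}$ and conductances $c_e>0$. Functions on $V$ are extended by $0$ at $\partial$. We write $\CE(\phi)=\sum_e c_e(\nabla_e\phi)^2$, and we let $G$ be the inverse of the matrix of this quadratic form on $\R^V$. For $a\in(\R/\Z)^V$, set
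\[
\mu_a(\phi)=\frac{e^{-\beta\CE(\phi)/2}}{Z(a)}\quad(\phi\in a+\Z^V)\;,\qquad Z(a)=\sum_{\phi\in a+\Z^V}e^{-\beta\CE(\phi)/2}\;.
\]
Expectation under $\mu_a$ is denoted by $\av\cdot_a$. Under $\P$, with expectation $\E$, the substrate $a$ is uniform on $(\R/\Z)^V$.
\end{definition}

The box $D_N$ is the network with unit conductances in which $\Z^2\setminus D_N$ is glued into the vertex $\partial$. For $f\in\R^V$ we put $\phi(f)=\sum_xf(x)\phi(x)$ and
\[
v_a(f)=\av{\phi(f)^2}_a-\av{\phi(f)}_a^2\;,\qquad \sigma^2(f)=\beta^{-1}\sum_{x,y}f(x)G(x,y)f(y)\;.
\]
Thus $v_a(f)$ is the \emph{thermal variance} on the substrate $a$, and $\sigma^2(f)$ is its counterpart for the GFF.

\paragraph{Two kinds of fluctuations.}
The thermal mean $\av{\phi(0)}_a$ varies with the substrate. Its variance is predicted to be of order $(\log N)^2$ below a glass transition \cite{CO,TD,PRLSW}, and we do not study it here. Our subject is the motion of the surface around this mean when the substrate is held fixed. The closest earlier result is due to Garban and Sep\'ulveda, who extended the expansion of Fr\"ohlich and Spencer to arbitrary substrates.

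\begin{theorem}[{\cite[Theorem~1.8]{GS}}]\label{t:GS}
There exist $\beta_0,c>0$ such that $v_a(f)\ge c\,\sigma^2(f)$ on $D_N$, for all $\beta<\beta_0$ and all $N$, $a$ and $f$.
\end{theorem}

As they point out in \cite[Remark~1.9]{GS}, the behaviour at low temperature depends on the substrate. Indeed, the conclusion then fails for $a=0$. For the uniform substrate, physicists have long used the \emph{statistical tilt symmetry} \cite{SVBO,HF}, which gives
\begin{equation}\label{e:mean}
\E\,v_a(f)=\sigma^2(f)
\end{equation}
at all temperatures. This identity does not determine the behaviour of a typical sample. The continuum directed polymer satisfies the same identity, but its endpoint is localised in a window of order one, and the average comes from rare environments \cite{FH,DZ}. The variational solution of the present model \cite{Kor,GLD} suggests yet another behaviour, namely a mixture of massive states with random weights. To our knowledge, it was not known for large $\beta$ whether $v_a(\delta_0)$ diverges in probability.

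Among related rigorous works, we mention the GFF limit for $a=0$ at high temperature \cite{BPR}, the absence of translation covariant Gibbs states for planar solid-on-solid models in random media \cite{BK}, and recent delocalisation results for height functions with other types of disorder \cite{DEG,CDFL}.

\subsection{Overview of the main results}

We show in Theorem~\ref{t:A} that, for every $\beta>0$, the identity \eqref{e:mean} holds to leading order without the expectation. In particular,
\[
\frac{v_a(\delta_0)}{\log N}\longrightarrow\frac1{2\pi\beta}\qquad\text{in probability.}
\]
The quenched central limit theorem is Corollary~\ref{c:B}. The proof uses no expansion. It combines two properties of the difference $\psi=\phi^2-\phi^1$ of two independent samples, or \emph{replicas}, on the same substrate.

The first property is that, for any function $U$ of $\psi$, the variance of $\av U_a$ over the substrate is at most the average thermal variance of $U$. This holds because averaging over $a$ turns the discrete measure $\mu_a$ into a log-concave measure on $\R^V$. A version with three replicas shows that rare substrates do not contribute to \eqref{e:mean}. It yields Theorem~\ref{t:C}, which is valid on every network.

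The second property is planar: on the scale $\sqrt{\log N}$, the variable $\psi(f)$ is close to a mixture of centred Gaussians. We obtain it by reflecting $\psi$ inside its level lines. Such a mixture has a positive characteristic function, and the tilt symmetry then shows that the limiting Laplace transform of $\phi(f)$ has no complex zeros. The limit is therefore Gaussian, so the mixing variable has no thermal fluctuations. By the first property, it does not depend on the substrate either.

Reflections of level sets come from Sheffield's cluster swapping \cite{She}. Decompositions of height functions along nested level lines appear, for instance, in \cite{Lam,GL}. For the link between zero-free regions and central limit theorems, see \cite{LPRS,MS}.

\section{Main results}

Section~\ref{s:plane} contains the sharp statements for the planar model, and Section~\ref{s:net} the bounds that hold on all networks.

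\subsection{Quenched Gaussian fluctuations in the plane}\label{s:plane}

Here the network is $D_N$ and we write $G_N$ for its Green function. Recall that $G_N(0,0)=(2\pi)^{-1}\log N+O(1)$ and that $0\le G_N(x,y)\le C\log N$ for $N\ge2$.

\begin{theoremA}\label{t:A}
For every $\beta>0$ and $p\in[1,2)$,
\[
\lim_{N\to\infty}\;\sup_{\|f\|_1\le1}\;\E\biggl|\frac{v_a(f)-\sigma^2(f)}{\log N}\biggr|^p=0\;.
\]
\end{theoremA}

By polarisation, the thermal covariance of $\phi(x)$ and $\phi(y)$ is $\beta^{-1}G_N(x,y)+o(\log N)$ in $L^p(\P)$, uniformly in $x$ and $y$. The whole Laplace transform behaves in the same way.

\begin{corollaryA}\label{c:B}
For every $\beta>0$,
\begin{equation}\label{e:Laplace}
\lim_{N\to\infty}\;\sup_{\|f\|_1\le1}\;\sup_{t\neq0}\;\frac{1}{t^2\log N}\,\E\Bigl|\log\bigl\langle e^{t(\phi(f)-\av{\phi(f)}_a)}\bigr\rangle_a-\tfrac12t^2\sigma^2(f)\Bigr|=0\;.
\end{equation}
Moreover, let $x_N^1,\dots,x_N^k\in D_N$ be such that $G_N(x_N^i,x_N^j)/\log N\to\Sigma_{ij}$ for all $i,j$. Then the law under $\mu_a$ of
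\[
\biggl(\frac{\phi(x_N^i)-\av{\phi(x_N^i)}_a}{\sqrt{\log N}}\biggr)_{1\le i\le k}
\]
converges weakly, in $\P$-probability, to the centred Gaussian law with covariance $\Sigma/\beta$.
\end{corollaryA}

\begin{remark}
Both statements hold for any deterministic real boundary condition. Subtracting its harmonic extension from $\phi$ only translates $a$, and so preserves the law of the substrate.
\end{remark}

\begin{remark}
Theorem~\ref{t:A} is a statement on the scale $\log N$. It is compatible with the prediction of Hwa and Fisher \cite{HF} that the thermal variance of a macroscopic observable, which is of order one, remains random in the glass phase.
\end{remark}

\subsection{Bounds on general networks}\label{s:net}

Without planarity, we can still identify the order of the thermal variance.

\begin{theoremA}\label{t:C}
Consider any network, any $\beta>0$ and any $x\in V$, and write $v=v_a(\delta_x)$ and $\sigma^2=\sigma^2(\delta_x)$. For $p\in[1,2)$, there is a constant $C_p$ depending only on $p$ such that
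\begin{equation}\label{e:moment}
\E\,v^p\le C_p\,(1+\sigma^{2p})\;.
\end{equation}
Furthermore, there is a universal constant $C$ such that
\begin{equation}\label{e:lower}
\P\bigl(v\le\eps\sigma^2\bigr)\le\frac{C}{\log(1/\eps)}\qquad\text{whenever }\sigma^{-2}\le\eps<1\;.
\end{equation}
\end{theoremA}

\begin{remark}
Exhaust an infinite, connected, locally finite network by finite sets with wired boundary. If the network is recurrent, then \eqref{e:lower} shows that $v\to\infty$ in probability. If it is transient, then $\E\,v$ stays bounded by \eqref{e:mean}. In this sense, the model has no roughening transition on any network.
\end{remark}

Our last result bounds the decay of the oscillatory correlation functions.

\begin{theoremA}\label{t:D}
For any network, any $\beta>0$ and any $f\in\R^V$,
\[
\E\log\bigl|\av{e^{i\phi(f)}}_a\bigr|\ge-\tfrac12\sigma^2(f)\;.
\]
\end{theoremA}

On $D_N$, the effective resistance between distinct points $x$ and $y$ is at most $\pi^{-1}\log|x-y|+C$. Jensen's inequality then gives, at all temperatures,
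\[
\E\bigl|\av{e^{iq(\phi(x)-\phi(y))}}_a\bigr|\ge c(q,\beta)\,|x-y|^{-q^2/(2\pi\beta)}\;.
\]
Corollary~\ref{c:B} shows that Theorem~\ref{t:D} is asymptotically sharp for $f=q\delta_0/\sqrt{\log N}$. We do not prove a matching upper bound for a fixed charge $q$.

\subsection{Outline}

Section~\ref{s:prelim} records the tilt symmetry, from which we deduce Theorem~\ref{t:D}, and two consequences of discrete convexity. In Section~\ref{s:replica} we prove the three-replica inequality and Theorem~\ref{t:C}. Theorem~\ref{t:A} and Corollary~\ref{c:B} are proved in Section~\ref{s:limit}, assuming Proposition~\ref{p:mixture} on Gaussian mixtures. That proposition is the only place where planarity enters, and it is established in Section~\ref{s:mixture}. Appendix~\ref{s:tools} states the classical results that we use.

\section{Background and preliminaries}\label{s:prelim}

After fixing notation, we collect the elementary facts on which the rest of the paper depends. Throughout this section and the next, the network and $\beta$ are arbitrary.

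\subsection{Notation}

Given $a$, we let $\phi^1,\phi^2,\phi^3$ be independent samples of $\mu_a$, and we set $\psi=\phi^2-\phi^1\in\Z^V$. The bracket $\av\cdot_a$ also denotes the expectation over these replicas and over any auxiliary randomness, with $a$ fixed. We view $Z$ as a smooth, positive, $\Z^V$-periodic function on $\R^V$. The floor and ceiling of a vector are taken coordinatewise.

\subsection{The tilt symmetry}

\begin{lemma}\label{l:tilt}
Let $f\in\R^V$, $t\in\R$ and $h=\beta^{-1}Gf$. Under the probability measure proportional to $e^{t\phi(f)}\mu_a(\phi)$, the field $\phi-th$ has law $\mu_{a-th}$. Moreover,
\[
\E\log\av{e^{t\phi(f)}}_a=\tfrac12t^2\sigma^2(f)\;,\qquad\E\av{\phi(f)}_a=0\;,\qquad\E\,v_a(f)=\sigma^2(f)\;.
\]
\end{lemma}

\begin{proof}
Completing the square gives
\begin{equation}\label{e:square}
-\tfrac\beta2\CE(\phi)+t\phi(f)=-\tfrac\beta2\CE(\phi-th)+\tfrac12t^2\sigma^2(f)\;.
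\end{equation}
This proves the first claim, and shows that
\[
\log\av{e^{t\phi(f)}}_a=\tfrac12t^2\sigma^2(f)+\log Z(a-th)-\log Z(a)\;.
\]
Since $a-th$ is uniform, the first identity follows. The other two are its derivatives at $t=0$.
\end{proof}

Theorem~\ref{t:D} follows by making $t$ complex. This is the subharmonicity argument used for Lyapunov exponents by Herman \cite{Her} and Avila \cite{Avi}.

\begin{proof}[Proof of Theorem~\ref{t:D}]
For $z\in\mathbb C$, let
\[
\Theta(a,z)=\sum_{\phi\in a+\Z^V}e^{-\beta\CE(\phi-zh)/2}=Z(a)\,\av{e^{z\phi(f)}}_a\,e^{-z^2\sigma^2(f)/2}\;,
\]
where $\CE$ is extended as a polynomial and the second equality is \eqref{e:square}. This function is jointly continuous and entire in $z$. Hence $u(z)=\E\log|\Theta(a,z)|$ is subharmonic, and $u(0)$ is finite. We have $u(\bar z)=u(z)$. Since $\Theta(a,z+t)=\Theta(a-th,z)$ for real $t$, the function $u$ depends only on $\operatorname{Im}z$. By upper semicontinuity, it therefore attains its maximum over the strip $\{|\operatorname{Im}z|\le1\}$. The maximum principle gives $u(0)\le u(i)$, which is the claim.
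\end{proof}

\subsection{Discrete convexity}

For $B\subseteq V$, let $p_B$ be the law of $(\phi-a)|_B\in\Z^B$ under $\mu_a$, where we fix a representative of $a$ in $\R^V$. Let $\CE_B$ be the part of $\CE$ that comes from edges with both endpoints in $B\cup\{\partial\}$.

\begin{lemma}\label{l:mid}
For $k,k'\in\Z^B$, set $k^-=\lfloor(k+k')/2\rfloor$ and $k^+=\lceil(k+k')/2\rceil$. Then
\[
p_B(k)\,p_B(k')\le\exp\Bigl(-\frac\beta4\bigl(\CE_B(k'-k)-\CE_B(k^+-k^-)\bigr)\Bigr)\,p_B(k^-)\,p_B(k^+)\;.
\]
\end{lemma}

\begin{proof}
We have the identity
\begin{equation}\label{e:par}
\mu_a(\phi^1)\mu_a(\phi^2)=Z(a)^{-2}\,e^{-\beta\CE(\phi^1+\phi^2)/4}\,e^{-\beta\CE(\psi)/4}\;.
\end{equation}
Extend $k$ and $k'$ to $V$ in any way, and define $k^\pm$ on $V$ by the same formulas. Then $k^-+k^+=k+k'$, and $k^+-k^-\in\{0,1\}^V$ is the parity of $k'-k$. Hence $|\nabla_e(k^+-k^-)|\le|\nabla_e(k'-k)|$ for every edge $e$. By \eqref{e:par}, the stated inequality holds with the probabilities of the four extended configurations in place of $p_B$. We sum over the coordinates in $V\setminus B$ using Lemma~\ref{l:KL}.
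\end{proof}

Taking $B=\{x\}$, we find that the law of $\phi(x)$ is log-concave on $a(x)+\Z$. This fact is due to Sheffield \cite[Chapter~8]{She}. We need the following consequence.

\begin{lemma}\label{l:atom}
There is a universal constant $C_0$ such that, for all $a$, all $x\in V$ and all $t\ge1$,
\[
\av{\one_{\{|\psi(x)|\le t\}}}_a\le C_0\,t\,v_a(\delta_x)^{-1/2}\;.
\]
\end{lemma}

\begin{proof}
Translate $p=p_{\{x\}}$ so that its maximum $M$ is attained at $0$, and let $j=\lceil e/M\rceil$. We must have $p(\pm j)\le M/e$, since otherwise unimodality would force the total mass to exceed $1$. Log-concavity then gives $p(n)\le Me^{1-|n|/j}$ for all $n$. Hence $v_a(\delta_x)\le CMj^3\le C'M^{-2}$. The probability in the statement is at most $(2t+1)M$.
\end{proof}

\section{A three-replica inequality}\label{s:replica}

We first compare fluctuations over the substrate with thermal fluctuations, and then apply the comparison to prove Theorem~\ref{t:C}.

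\subsection{The inequality}

For $U:\Z^V\to\R$, we write $U_{ij}=U(\phi^j-\phi^i)$.

\begin{proposition}\label{p:three}
If $\E\av{U_{12}^2}_a<\infty$, then
\begin{equation}\label{e:three}
2\,\E\av{U_{12}U_{13}}_a-\E\av{U_{12}^2}_a\le\bigl(\E\av{U_{12}}_a\bigr)^2\;.
\end{equation}
In particular,
\begin{equation}\label{e:two}
\Var_{\P}\bigl(\av{U_{12}}_a\bigr)\le\E\bigl[\av{U_{12}^2}_a-\av{U_{12}}_a^2\bigr]\;.
\end{equation}
\end{proposition}

\begin{remark}
With an equality sign, \eqref{e:three} would have the form of the first Ghirlanda--Guerra identity \cite{GG}. The inequality requires neither a limit nor a perturbation of the Hamiltonian.
\end{remark}

\begin{proof}
By truncation, we may assume that $U$ is bounded. After averaging over $a$, the field $\phi^1$ has the density
\[
w(\phi)=\frac{e^{-\beta\CE(\phi)/2}}{Z(\phi)}=\Bigl(\sum_{k\in\Z^V}e^{-\beta\CE(\phi,k)-\beta\CE(k)/2}\Bigr)^{-1}
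\]
on $\R^V$, where $\CE(\cdot,\cdot)$ is the bilinear form associated with $\CE$. The field $\phi^1$ determines $a$. Given $\phi^1=\phi$, the probability that $\psi=k$ is $w(\phi)e^{-\beta\CE(\phi,k)-\beta\CE(k)/2}$. Writing $\av\cdot^\phi$ for this conditional expectation, we define
\[
M(\kappa)=\int_{\R^V}\Bigl(\sum_{k\in\Z^V}e^{-\beta\CE(\phi,k)-\beta\CE(k)/2+\kappa U(k)}\Bigr)^{-1}d\phi=\int_{\R^V}\frac{w(\phi)\,d\phi}{\av{e^{\kappa U(\psi)}}^\phi}\;.
\]
Every exponent in the sum is an affine function of $(\phi,\kappa)$. The integrand is therefore jointly log-concave, and $M$ is log-concave by Lemma~\ref{l:Prekopa}. Since $U$ is bounded, we may differentiate under the integral, which gives
\[
M(0)=1\;,\qquad M'(0)=-\E\av{U_{12}}_a\;,\qquad M''(0)=2\,\E\av{U_{12}U_{13}}_a-\E\av{U_{12}^2}_a\;.
\]
Thus \eqref{e:three} is the inequality $M(0)M''(0)\le M'(0)^2$. Finally, $U_{12}$ and $U_{13}$ are independent and identically distributed given $\phi^1$. Hence $\av{U_{12}U_{13}}_a\ge\av{U_{12}}_a^2$, and \eqref{e:two} follows.
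\end{proof}

Since $Z$ is bounded below, $w$ has Gaussian tails. The proposition thus applies to every $U$ of polynomial growth.

\subsection{The order of the thermal variance}

\begin{proof}[Proof of Theorem~\ref{t:C}]
\textbf{Step 1:} We prove \eqref{e:moment} by taking $U(k)=|k(x)|^p$. Symmetrising \eqref{e:three} over the three replicas, and using $\E\av{\psi(x)^2}_a=2\sigma^2$, we obtain
\begin{equation}\label{e:heron}
\E\av H_a\le3\bigl(\E\av{|\psi(x)|^p}_a\bigr)^2\le3\,(2\sigma^2)^p\;,
\end{equation}
where
\[
H=2(U_{12}U_{13}+U_{12}U_{23}+U_{13}U_{23})-U_{12}^2-U_{13}^2-U_{23}^2\;.
\]
Put the three numbers $\phi^i(x)$ in increasing order, and let $g_1,g_2\ge0$ be the two gaps between them. Then
\[
H=4(g_1g_2)^p-\bigl((g_1+g_2)^p-g_1^p-g_2^p\bigr)^2\;.
\]
This vanishes if $g_1g_2=0$. Otherwise, consider the ratio
\[
\frac{(g_1+g_2)^p-g_1^p-g_2^p}{2(g_1g_2)^{p/2}}\;.
\]
It is a non-negative continuous function of $g_1/g_2\in(0,\infty)$. Because $p<2$, it tends to $0$ at both ends, and it is smaller than $1$ by the strict subadditivity of $g\mapsto g^{p/2}$. Its supremum is therefore smaller than $1$, so that $H\ge c_p(g_1g_2)^p$ with $c_p>0$.

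Let $t=\sqrt v/(6C_0)$. If $t\ge1$, then Lemma~\ref{l:atom} and a union bound over the three pairs show that both gaps exceed $t$ with probability at least $1/2$. Hence $\av H_a\ge c_pt^{2p}/2$ whenever $v\ge36C_0^2$. Together with \eqref{e:heron} and $H\ge0$, this gives \eqref{e:moment}.

\textbf{Step 2:} We prove \eqref{e:lower}, whose hypothesis implies $\sigma>1$. By Lemma~\ref{l:tilt} and H\"older's inequality,
\[
\sigma^2/2\le\E\bigl[v\,\one_{\{v\ge\sigma^2/2\}}\bigr]\le(\E\,v^{3/2})^{2/3}\,\P(v\ge\sigma^2/2)^{1/3}\;.
\]
Step~1 thus bounds $\P(v\ge\sigma^2/2)$ from below by a positive universal constant. For $t\ge1$, set $Y_t=\av{\one_{\{|\psi(x)|\le t\}}}_a$ and $y_t=\E Y_t$. Lemma~\ref{l:atom} and Chebyshev's inequality give
\begin{equation}\label{e:Yt}
Y_t\le C_0t/\sqrt v\;,\qquad1-Y_t\le2v/t^2\;.
\end{equation}
In particular, there is a universal $c>0$ such that $1-y_t\ge c$ for $1\le t\le c\sigma$.

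Now apply \eqref{e:two} to the indicator function defining $Y_t$. This gives
\[
y_t(1-y_t)=\Var_\P(Y_t)+\E[Y_t(1-Y_t)]\le2\,\E[Y_t(1-Y_t)]\;.
\]
By \eqref{e:Yt}, the sum of $Y_t(1-Y_t)$ over $t\in\{1,2,4,\dots\}$ is bounded by a universal constant. The same is then true of the sum of $y_t$ over those dyadic $t$ that are at most $c\sigma$. Let $t_0=2\sqrt\eps\,\sigma\ge2$. The interval $[t_0,c\sigma]$ contains at least $\log_2(c/(2\sqrt\eps))-1$ dyadic numbers, and $y_t$ is non-decreasing. It follows that $y_{t_0}\le C/\log(1/\eps)$. Finally, \eqref{e:Yt} gives $Y_{t_0}\ge1/2$ on $\{v\le\eps\sigma^2\}$, so this event has probability at most $2y_{t_0}$.
\end{proof}

\section{Identification of the limit}\label{s:limit}

From now on the network is $D_N$, the parameter $\beta$ is fixed, and $s=s_N=\sqrt{\log N}$. We state the planar input in Section~\ref{s:input} and deduce the remaining main results in Section~\ref{s:proofA}.

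\subsection{Gaussian mixtures}\label{s:input}

We call a random variable \emph{subordinate to $\psi$} if its conditional law given $(a,\phi^1,\phi^2)$ depends only on $\psi$.

\begin{proposition}\label{p:mixture}
Let $f_N\in\R^{D_N}$ satisfy $\|f_N\|_1\le1$. There exist random variables $\tau_N\ge0$, subordinate to $\psi$, such that for every $q\in\R$,
\[
\lim_{N\to\infty}\E\bigl|\av{e^{iq\psi(f_N)/s}}_a-\av{e^{-q^2\tau_N/2}}_a\bigr|=0\;.
\]
\end{proposition}

The proof occupies Section~\ref{s:mixture}.

\subsection{Convergence of the variance and of the Laplace transform}\label{s:proofA}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Let $\|f_N\|_1\le1$. The Cauchy--Schwarz inequality gives $v_a(f_N)\le\sum_x|f_N(x)|v_a(\delta_x)$. By \eqref{e:moment}, the sequence $v_a(f_N)/s^2$ is therefore bounded in $L^p(\P)$ for every $p<2$. It is thus enough to show that every subsequence has a further subsequence along which $(v_a(f_N)-\sigma^2(f_N))/s^2\to0$ in probability. We may assume that $\sigma^2(f_N)/s^2$ converges to some $\sigma_\infty^2<\infty$.

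\textbf{Step 1:} We extract a limit. Consider the random entire functions
\[
\Phi_N(z)=\bigl\langle\exp\bigl(z(\phi(f_N)-\av{\phi(f_N)}_a)/s\bigr)\bigr\rangle_a\;.
\]
They satisfy $\Phi_N(0)=1$, $\Phi_N'(0)=0$ and $|\Phi_N(z)|\le\Phi_N(\operatorname{Re}z)$. On $\R$ they are convex and at least $1$. Lemma~\ref{l:tilt} gives $\E\log\Phi_N(t)\to\sigma_\infty^2t^2/2$ for real $t$. By Markov's inequality and Montel's theorem, $(\Phi_N)$ is tight for locally uniform convergence.

Let $\pi_N$ be the conditional law of $\tau_N$ given $a$, viewed as a random probability measure on the compact space $[0,\infty]$. Along a subsequence, $(\Phi_N,\pi_N)$ converges in law to a pair $(\Phi,\pi)$. The function $\Phi$ inherits the deterministic properties listed above, and $v_a(f_N)/s^2=\Phi_N''(0)$ converges in law to $v=\Phi''(0)$. By uniform integrability and Lemma~\ref{l:tilt},
\begin{equation}\label{e:Ev}
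\E\,v=\sigma_\infty^2\;.
\end{equation}
Fatou's lemma gives $\E\log\Phi(t)\le\sigma_\infty^2t^2/2$. Hence $\sum_{j\ge0}2^{-5j/2}\log\bigl(\Phi(2^j)\Phi(-2^j)\bigr)$ is almost surely finite. By convexity, there is a finite random constant $A$ such that
\begin{equation}\label{e:growth}
\log|\Phi(z)|\le A\,(1+|z|)^{5/2}\qquad\text{for all }z\in\mathbb C\;.
\end{equation}

\textbf{Step 2:} We show that $\Phi$ has no zeros. Since $|\Phi_N(iq)|^2=\av{e^{iq\psi(f_N)/s}}_a$, Proposition~\ref{p:mixture} implies that, almost surely,
\begin{equation}\label{e:mix}
|\Phi(iq)|^2=\int e^{-q^2\tau/2}\,\pi(d\tau)
\end{equation}
for all rational $q\ne0$. By continuity, this holds for all real $q\neq0$. As $q\to0$, the left-hand side is $1-vq^2+o(q^2)$, so monotone convergence gives $\int\tau\,\pi(d\tau)=2v$. Jensen's inequality then yields $|\Phi(iq)|\ge e^{-vq^2/2}$.

By the first part of Lemma~\ref{l:tilt}, for fixed $q$ the law of the pair
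\[
\bigl(|\Phi_N(t+iq)|/\Phi_N(t),\;(\log\Phi_N)''(t)\bigr)
\]
does not depend on $t\in\R$. This property passes to the limit. Consequently, almost surely,
\[
|\Phi(t+iq)|\ge\Phi(t)\exp\bigl(-\tfrac12q^2(\log\Phi)''(t)\bigr)
\]
for all rational $t$ and $q$. Both sides are continuous, so the inequality holds for all real $t$ and $q$. Its right-hand side is positive.

\textbf{Step 3:} We identify the limit. By Step~2, the bound \eqref{e:growth} and Lemma~\ref{l:Had}, we have $\Phi(z)=e^{vz^2/2}$. Uniqueness of the Laplace transform in \eqref{e:mix} gives $\pi=\delta_{2v}$.

Let $U(k)$ be the conditional expectation of $e^{-\tau_N}$ given $\psi=k$. This function does not depend on $a$, because $\tau_N$ is subordinate to $\psi$. By \eqref{e:two} and Jensen's inequality,
\[
\Var_\P\Bigl(\int e^{-\tau}\pi_N(d\tau)\Bigr)\le\E\Bigl[\int e^{-2\tau}\pi_N(d\tau)-\Bigl(\int e^{-\tau}\pi_N(d\tau)\Bigr)^2\Bigr]\;.
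\]
The right-hand side tends to $0$, since $\pi$ is a Dirac mass. The left-hand side tends to the variance of $e^{-2v}$. Hence $v$ is deterministic, and \eqref{e:Ev} gives $v=\sigma_\infty^2$. Convergence in law to a constant implies convergence in probability, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:B}]
By Lemma~\ref{l:tilt} and Taylor's formula,
\[
\log\bigl\langle e^{t(\phi(f)-\av{\phi(f)}_a)}\bigr\rangle_a=t^2\int_0^1(1-r)\,v_{a-rth}(f)\,dr\;.
\]
Each substrate $a-rth$ is uniform. The expectation in \eqref{e:Laplace} is therefore at most $\frac12t^2\,\E|v_a(f)-\sigma^2(f)|$, and \eqref{e:Laplace} follows from Theorem~\ref{t:A}.

Apply this to linear combinations of the $\delta_{x_N^i}$, with $t$ of order $1/s$. We find that the quenched Laplace transform of the vector in the statement converges in probability to the Gaussian one at each point of $\R^k$. Every subsequence has a further subsequence along which, almost surely, this convergence holds at all rational points. By convexity it then holds everywhere, which implies weak convergence.
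\end{proof}

\section{Proof of Proposition~\ref{p:mixture}}\label{s:mixture}

The plan is to reflect $\psi$ inside its level lines at heights in $K\Z$, where $K$ is a small multiple of $s$. One difficulty is that the largest gradients of $\psi$ may also be of order $s$, so that different levels can meet on a single face of $\Z^2$.

In Section~\ref{s:sub} we represent $\psi$ as a uniformly chosen height function on a subdivided lattice. In Section~\ref{s:short} we show that every face is enclosed by a contour along which $\psi$ varies little. Section~\ref{s:reflect} uses these contours to discard the spurious parts of the level sets and to construct the reflections. We conclude in Section~\ref{s:end}.

\subsection{Subdividing the edges}\label{s:sub}

Let $W_m(n)$ be the number of walks from $0$ to $n$ with $m$ steps, each equal to $\pm1$.

\begin{lemma}\label{l:walks}
There are numbers $0\le b_m\le e^{-\beta m^2/4}$ such that $e^{-\beta n^2/4}=\sum_{m\ge0}b_mW_m(n)$ for all $n\in\Z$.
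\end{lemma}

\begin{proof}
Put $r=e^{-\beta}$ and $u=z+z^{-1}$. Note that $(1+yz^2)(1+yz^{-2})=(1-y)^2+yu^2$. Lemma~\ref{l:Jacobi}, applied with $\zeta=z^2$ and with $\zeta=rz^2$, gives
\begin{align*}
\sum_{n\text{ even}}e^{-\beta n^2/4}z^n&=\prod_{j\ge1}(1-r^{2j})\bigl((1-r^{2j-1})^2+r^{2j-1}u^2\bigr)\;,\\
\sum_{n\text{ odd}}e^{-\beta n^2/4}z^n&=r^{1/4}\,u\prod_{j\ge1}(1-r^{2j})\bigl((1-r^{2j})^2+r^{2j}u^2\bigr)\;.
\end{align*}
The sum of the two right-hand sides is an entire series $\sum_mb_mu^m$ with $b_m\ge0$. Comparing coefficients of $z^n$ proves the identity. The upper bound follows from $W_m(m)=1$.
\end{proof}

Orient the edges arbitrarily. Given $(a,\phi^1,\phi^2)$, we attach an independent walk from $0$ to $n=\nabla_e\psi$ to each edge $e$ that has an endpoint in $D_N$. Each such walk with $m$ steps is chosen with probability $b_me^{\beta n^2/4}$. We call the number of steps $m_e$ the \emph{length} of $e$, and we set $m_e=0$ for all other edges of $\Z^2$.

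Let $\CG$ be the plane graph obtained from $\Z^2$ by subdividing every edge with $m_e\ge1$ into $m_e$ \emph{unit links}. An edge with $m_e=0$ is kept as one \emph{flat link}. A \emph{height function} is a map from the vertices of $\CG$ to $\Z$ that vanishes on $\Z^2\setminus D_N$, changes by $\pm1$ along unit links, and is constant along flat links. Once the flat links are contracted, these are graph homomorphisms into $\Z$, as studied in \cite{BHM}. The walks extend $\psi$ to a height function, which we still denote by $\psi$. Any function of $m=(m_e)$ and of this extension is subordinate to the original $\psi$.

\begin{lemma}\label{l:uniform}
Given $a$ and $m$, the extension $\psi$ is uniform on the finite set of height functions of $\CG$.
\end{lemma}

\begin{proof}
In \eqref{e:par}, the only constraint linking $\phi^1+\phi^2$ and $\psi$ is that $\phi^1+\phi^2-2a\equiv\psi$ modulo $2$. The probability of $\psi\in\Z^{D_N}$ is therefore $e^{-\beta\CE(\psi)/4}$ times a function of $a$ and of the parity of $\psi$. The joint probability of $\psi$ and the walks is $\prod_eb_{m_e}$ times that same function. Since $m$ determines the parity of $\psi$, this probability depends only on $a$ and $m$.
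\end{proof}

If $\nabla_e\psi=n$ and $j^2>2n^2$, then the conditional probability that $m_e=j$ is at most $2^je^{-\beta(j^2-n^2)/4}\le2^je^{-\beta j^2/8}$. With a constant $C$ depending only on $\beta$, it follows that
\begin{equation}\label{e:length}
\bigl\langle e^{\beta m_e^2/16}\bigm|\nabla_e\psi=n\bigr\rangle_a\le Ce^{\beta n^2/8}\;,\qquad\bigl\langle m_e\bigm|\nabla_e\psi=n\bigr\rangle_a\le C+2|n|\;.
\end{equation}
The effective resistance across an edge is at most $1$, so Lemma~\ref{l:tilt} gives $\E\av{(\nabla_e\psi)^2}_a\le2/\beta$. Hence
\begin{equation}\label{e:meanlength}
\sup_{N,e}\,\E\av{m_e}_a<\infty\;.
\end{equation}

\subsection{Short contours}\label{s:short}

Fix $\eps\in(0,1)$ and set $K=\lceil\eps s\rceil$. Fix also an integer $R$, independent of $N$, such that $\beta\eps^2\log R\ge64000$. By a \emph{square} we mean a set $u+[-r,r]^2\subset\R^2$ with $u\in\Z^2$ and $r\in\{1,\dots,R\}$.

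\begin{definition}
A square $Q$ is \emph{short} if $\sum_{e\subset\partial Q}m_e\le K/10$. We call $m$ \emph{good} if every $u\in\Z^2$ is the centre of a short square.
\end{definition}

The next lemma is a length--area argument.

\begin{lemma}\label{l:good}
We have $\E\av{\one_{\{m\text{ is good}\}}}_a\to1$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $S_u$ be the sum of $m_e^2$ over the edges contained in $u+[-R,R]^2$. The boundary of $u+[-r,r]^2$ has $8r$ edges, and these boundaries are disjoint for different $r$. If none of these squares is short, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:Su}
S_u\ge\sum_{r=1}^R\frac{K^2}{800\,r}\ge\frac{80}\beta\log N\;.
\end{equation}

Let $B=D_N\cap(u+[-R,R]^2)$. We may assume that $B$ is non-empty, as otherwise $S_u=0$. For $\eta\in\Z^B$, sum the inequality of Lemma~\ref{l:mid} over all pairs with $k'-k=\eta$. Distinct pairs give distinct pairs $(k^-,k^+)$, and $\CE_B(k^+-k^-)\le4|B|$. Therefore
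\[
\av{\one_{\{\psi|_B=\eta\}}}_a\le e^{\beta|B|}\,e^{-\beta\CE_B(\eta)/4}\;.
\]
Let $F$ be the event that $|\psi|\le N^2$ on $D_N$. The lengths are independent given $\psi|_{D_N}$, so \eqref{e:length} yields
\[
\av{e^{\beta S_u/16}\one_F}_a\le C\sum_{\eta\in\Z^B:\,\|\eta\|_\infty\le N^2}e^{-\beta\CE_B(\eta)/8}\le C'N^2\;.
\]
Here $C$ and $C'$ depend only on $\beta$ and $R$. For the last bound, we summed over the value of $\eta$ at one vertex and over its gradients along a spanning tree of the rectangle $B$.

By Markov's inequality, the probability that both $F$ and \eqref{e:Su} occur is at most $C'N^{-3}$. There are $O(N^2)$ vertices $u$ to consider. Finally, Lemma~\ref{l:tilt} and Chebyshev's inequality give $\E\av{\one_{F^c}}_a=O(N^{-2}\log N)$.
\end{proof}

\subsection{Level lines and reflections}\label{s:reflect}

In this subsection we fix a good $m$, and $\psi$ is any height function on $\CG$. All vertices and paths are those of $\CG$.

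A \emph{tile} is a short square that is maximal for inclusion. Every face of $\Z^2$, and hence every link, lies in a tile. Let $\Gamma$ be the union of the boundaries of the tiles, and put $\delta=K/20$. Along the boundary of a tile, $\psi$ oscillates by at most $\delta$. If two squares intersect and have disjoint boundaries, then one contains the other. The boundaries of two intersecting tiles therefore share a vertex. For every tile $Q$, this gives the following property.
\begin{itemize}
\item[(T)] The height of any vertex of $\Gamma\cap Q$ is within $\delta$ of the height of some vertex of $\partial Q$. In particular, $\psi$ oscillates by at most $3\delta$ on $\Gamma\cap Q$.
\end{itemize}

\begin{definition}
A vertex $z$ is \emph{active} if, for every tile $Q$ containing $z$,
\begin{equation}\label{e:active}
\psi(z)\in K\Z\qquad\text{and}\qquad\max_{\partial Q}|\psi-\psi(z)|<K/2\;.
\end{equation}
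\end{definition}

We record two properties of active vertices.
\begin{itemize}
\item[(A1)] Active vertices in a common tile, and in particular on a common face, have the same height.
\item[(A2)] Let $z$ lie in a tile $Q$. If $\psi(z)\in K\Z$ is within $3\delta$ of the height of some vertex of $\Gamma\cap Q$, then $z$ is active.
\end{itemize}
The first is immediate from \eqref{e:active}. For the second, (T) shows that $\psi(z)$ is within $4\delta$ of a height on $\partial Q$. The boundary of any tile containing $z$ meets $\partial Q$, so all its heights are within $6\delta<K/2$ of $\psi(z)$.

For $x\in\Z^2$, let $L(x)$ be the total length of the edges contained in $x+[-2R,2R]^2$.

\begin{lemma}\label{l:path}
Let $z_0,\dots,z_n$ be a path such that $z_0$ is active and $z_1,\dots,z_{n-1}$ are not. If $z_n$ is active, then $\psi(z_n)-\psi(z_0)\in\{-K,0,K\}$. If $z_n\in\Z^2$, then $|\psi(z_n)-\psi(z_0)|\le2K+L(z_n)$.
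\end{lemma}

\begin{proof}
Assume that $n\ge1$, and let $\ell=\psi(z_0)$. Both claims follow once we find a tile $Q\ni z_n$ such that
\begin{equation}\label{e:lasttile}
\max_{\partial Q}|\psi-\ell|<K+2\delta\;.
\end{equation}
Let $w_1,\dots,w_k$ be the successive visits of $z_1,\dots,z_{n-1}$ to $\Gamma$. They cut the path into $k+1$ pieces. Each piece stays inside any tile that contains its first link, since it could only leave through a vertex of $\Gamma$. If $k=0$, then \eqref{e:lasttile} holds because $z_0$ is active.

Suppose that $k\ge1$. By (T) and \eqref{e:active}, we have $|\psi(w_1)-\ell|<K/2+\delta<K$. Suppose that $|\psi(w_j)-\ell|<K\le|\psi(w_{j+1})-\ell|$ for some $j$. The piece from $w_j$ to $w_{j+1}$ then contains a vertex whose height equals $\ell\pm K$ and lies between $\psi(w_j)$ and $\psi(w_{j+1})$. This vertex is active by (T) and (A2), which is a contradiction. Hence $|\psi(w_k)-\ell|<K$. By (T), the tile containing the last piece satisfies \eqref{e:lasttile}.
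\end{proof}

Fix a vertex $o\in\Z^2$ so far from $D_N$ that $\psi$ vanishes on all squares containing it. It is active and has height $0$. Given a path, list its active vertices in order, and define its \emph{cost} as the number of changes of height along this list. The \emph{depth} $\dep(z)$ is the smallest cost of a path from $o$ to $z$. It vanishes on $\Z^2\setminus D_N$.

A \emph{cluster of generation $j\ge0$} is a connected component of $\{\dep\ge j\}$. The only cluster of generation $0$ is $\CG$ itself, and we set $\ell(\CG)=0$. A cluster $C$ of generation $j\ge1$ is finite. It is contained in a unique cluster $C^-$ of generation $j-1$, which we call its parent. We write $\partial C$ for the set of vertices of $C$ that have a neighbour outside $C$.

\begin{lemma}\label{l:clusters}
Let $C$ be a cluster of generation $j\ge1$. All vertices of $\partial C$ are active, have depth $j$, and have the same height $\ell(C)$. Moreover $\ell(C)-\ell(C^-)=\pm K$. Finally, if $x\in\Z^2$ and $C(x)$ is the cluster of generation $\dep(x)$ containing $x$, then
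\begin{equation}\label{e:approx}
|\psi(x)-\ell(C(x))|\le2K+L(x)\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $z\in\partial C$ have the neighbour $z'\notin C$, so that $\dep(z')<j\le\dep(z)$. Appending $z$ to an optimal path from $o$ to $z'$ must increase the cost. Hence $z$ is active, $\dep(z)=j$ and $\dep(z')=j-1$.

The depth along an optimal path never exceeds the depth of its endpoint, so $\{\dep<j\}$ is connected. Every cluster of generation $j$ is adjacent to this set. The complement of $C$ is therefore connected as well.

Let $E$ be the set of links joining $C$ to its complement. Let $\ell$ be a height that occurs on $\partial C$, and let $E_\ell\subseteq E$ consist of the links whose endpoint in $C$ has height $\ell$. The boundary of a face contains an even number of links of $E$. By (A1), either all of them or none of them belong to $E_\ell$. Every cycle of $\CG$ is a sum modulo $2$ of face boundaries, so every cycle contains an even number of links of $E_\ell$. On the other hand, since $C$ and its complement are connected, any two links of $E$ lie on a cycle that uses no other link of $E$. Hence $E_\ell=E$, which means that $\psi$ is constant on $\partial C$.

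We next claim that the last active vertex on an optimal path from $o$ to any vertex $y$ has height $\ell(C(y))$, where $C(y)$ is defined as in the statement. This is clear if $\dep(y)=0$. Otherwise, consider the last time that the path enters $C(y)$. It does so at a vertex of $\partial C(y)$, by which time it has accumulated a cost of at least $\dep(y)$. No further change of height can occur along its active vertices, which proves the claim.

With $y=x$, the claim and Lemma~\ref{l:path} give \eqref{e:approx}. With $y=z'$, for which $C(z')=C^-$, they give $\ell(C)-\ell(C^-)\in\{-K,0,K\}$. The value $0$ is excluded because appending $z$ increases the cost.
\end{proof}

For a cluster $P$, let $T_P\psi$ be equal to $2\ell(P)-\psi$ on $P$ and to $\psi$ elsewhere.

\begin{lemma}\label{l:reflect}
The map $T_P\psi$ is a height function. It has the same active vertices and the same depth function as $\psi$, and hence the same clusters.
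\end{lemma}

\begin{proof}
If $P=\CG$, then $T_P\psi=-\psi$ and there is nothing to prove. Otherwise, $P$ is disjoint from $\Z^2\setminus D_N$ and $T_P\psi=\psi$ on $\partial P$, so $T_P\psi$ is a height function.

We check that \eqref{e:active} is unaffected for every tile $Q$ and every $z\in Q$. If $Q$ contains no vertex of $\partial P$, then the connected graph $\CG\cap Q$ lies either inside $P$ or outside $P$, and the assertion is clear. If $Q$ contains a vertex of $\partial P$, then that vertex is active, so $|\psi-\ell(P)|<K/2$ on $\partial Q$. The reflection preserves $|\psi-\ell(P)|$. For both height functions, \eqref{e:active} therefore holds exactly when $\psi(z)=\ell(P)$.

Now consider two consecutive active vertices on a path. Since all vertices of $\partial P$ are active, it is impossible that one of the two lies in $P\setminus\partial P$ and the other outside $P$. Thus either both heights are reflected or both are unchanged. It follows that the cost of every path is preserved.
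\end{proof}

\subsection{Conclusion}\label{s:end}

\begin{proof}[Proof of Proposition~\ref{p:mixture}]
Write $f=f_N$, and suppose that $m$ is good. For a cluster $P$, set
\[
\xi_P=\sum_{C:\,C^-=P}\frac{\ell(C)-\ell(P)}K\sum_{x\in C\cap D_N}f(x)\;.
\]
The children of $P$ are disjoint, so $|\xi_P|\le1$ by Lemma~\ref{l:clusters}. Expanding $\ell(C(x))$ as a telescopic sum over the ancestors of $C(x)$, we obtain from \eqref{e:approx} that
\begin{equation}\label{e:decomp}
\Bigl|\psi(f)-K\sum_P\xi_P\Bigr|\le2K+\sum_x|f(x)|L(x)\;.
\end{equation}
We define $\tau^\eps_N=(K/s)^2\sum_P\xi_P^2$ if $m$ is good, and $\tau_N^\eps=0$ otherwise. This variable is subordinate to $\psi$.

Condition on $a$, on a good $m$, and on the family of clusters. By Lemmas~\ref{l:uniform} and~\ref{l:reflect}, every $T_P$ is an involution that preserves the conditional law of $\psi$. It reverses the sign of $\xi_{P'}$ when $P'$ is $P$ or a descendant of $P$, and it fixes the other $\xi_{P'}$. Composing $T_P$ with the reflections of the children of $P$ reverses the sign of $\xi_P$ alone. The conditional law of $(\xi_P)$ is thus invariant under all changes of sign. For $\theta\in\R$, this gives
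\begin{equation}\label{e:cos}
\bigl\langle e^{i\theta\sum_P\xi_P}\bigm|m\bigr\rangle_a=\Bigl\langle\prod_P\cos(\theta\xi_P)\Bigm|m\Bigr\rangle_a\;.
\end{equation}

Take $\theta=qK/s$ and assume that $|\theta|\le1$. For $|y|\le1$, we have $e^{-y^2/2-y^4}\le\cos y\le e^{-y^2/2}$. With $Y=\theta^2\sum_P\xi_P^2=q^2\tau_N^\eps$, it follows that
\[
0\le e^{-Y/2}-\prod_P\cos(\theta\xi_P)\le\theta^2Ye^{-Y/2}\le\theta^2\;.
\]
Combining this with \eqref{e:decomp}, \eqref{e:cos} and \eqref{e:meanlength}, we arrive at
\[
\E\bigl|\av{e^{iq\psi(f)/s}}_a-\av{e^{-q^2\tau^\eps_N/2}}_a\bigr|\le\frac{|q|(2K+CR^2)}s+\frac{q^2K^2}{s^2}+2\,\E\av{\one_{\{m\text{ is not good}\}}}_a\;,
\]
where $C$ depends only on $\beta$. For large $N$, this bound applies to all $|q|\le\eps^{-1/2}$. By Lemma~\ref{l:good}, its supremum over these $q$ converges to $2\sqrt\eps+\eps$ as $N\to\infty$. The proposition follows by taking $\tau_N=\tau_N^{\eps_N}$, with $\eps_N\to0$ sufficiently slowly.
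\end{proof}

\appendix

\section{Classical toolbox}\label{s:tools}

We state here the external results used in the proofs. The first is Pr\'ekopa's theorem \cite{Pre}.

\begin{lemma}\label{l:Prekopa}
If $F:\R^n\times\R\to[0,\infty)$ is log-concave, then so is $\kappa\mapsto\int_{\R^n}F(\phi,\kappa)\,d\phi$.
\end{lemma}

Its discrete counterpart is due to Klartag and Lehec \cite[Theorem~1.4]{KL}. For the statement on $\Z^n$, see also \cite{HKS}.

\begin{lemma}\label{l:KL}
Let $F_1,\dots,F_4:\Z^n\to[0,\infty)$ be such that
\[
F_1(k)F_2(k')\le F_3\bigl(\lfloor(k+k')/2\rfloor\bigr)\,F_4\bigl(\lceil(k+k')/2\rceil\bigr)\qquad\text{for all }k,k'\in\Z^n\;.
\]
Then $(\sum F_1)(\sum F_2)\le(\sum F_3)(\sum F_4)$.
\end{lemma}

Next comes the zero-free case of Hadamard's factorisation theorem.

\begin{lemma}\label{l:Had}
Let $\Phi$ be an entire function without zeros. If $\log|\Phi(z)|\le A(1+|z|)^\alpha$ for some $A<\infty$ and $\alpha<3$, then $\Phi$ is the exponential of a polynomial of degree at most $2$.
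\end{lemma}

The last is Jacobi's triple product identity.

\begin{lemma}\label{l:Jacobi}
For $0<r<1$ and $\zeta\in\mathbb C\setminus\{0\}$,
\[
\sum_{n\in\Z}r^{n^2}\zeta^n=\prod_{j\ge1}(1-r^{2j})(1+r^{2j-1}\zeta)(1+r^{2j-1}\zeta^{-1})\;.
\]
\end{lemma}

\end{document}
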